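\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{con}[theorem]{Convention}
\newtheorem{alg}[theorem]{Algorithm}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathbb M}\newcommand{\HH}{\mathcal H}
\newcommand{\lt}{\mathtt t}\newcommand{\lm}{\mathtt m}
\newcommand{\lc}{\mathtt c}\newcommand{\lh}{\mathtt h}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Pic}{Pic}

\title{Non-Computable Effective Cones and Invariant Rings\\ in Arbitrary Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

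\begin{document}
\maketitle

\begin{abstract}
We construct a smooth projective rational variety $Y$, defined over the prime field, for which no algorithm decides whether a given divisor is big, whether it is pseudoeffective, or whether it has an effective multiple. In particular, the Iitaka dimension is not computable. The Cox ring of $Y$ is the invariant ring of a linear action of a vector group. We obtain one connected solvable group $G$ and a computable sequence of $G$-modules of one dimension whose invariant rings are all finitely generated, although it is undecidable which of them contain a non-constant element. So there is no algorithm that finds generators of an invariant ring known to be finitely generated, and none that finds Nagata's quasi-affine quotient. This answers questions of Derksen and Kemper.
\end{abstract}

\section*{Introduction}

We fix an algebraically closed field $K$ of any characteristic. A finite-dimensional module $V$ over an affine algebraic group $G$ has an invariant ring $K[V]^G$. A divisor class $D$ on a smooth projective variety $Y$ has a section ring
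\[
R(Y,D):=\bigoplus_{k\ge0}H^0(Y,kD).
\]
We call $D$ \emph{$\QQ$-effective} if $R(Y,D)\ne K$. It is \emph{pseudoeffective} if it lies in the closed cone spanned by the numerical classes of effective divisors. It is \emph{big} if it lies in the interior of this cone, or equivalently if its large multiples define birational maps (see \cite[Section~2.2]{La}). In both kinds of rings, each homogeneous component can be computed. The following problems concern all components at once.
\begin{enumerate}
\item Compute generators of $K[V]^G$, given that it is finitely generated.
\item Compute a quasi-affine variety $U$ with $K[U]\cong K[V]^G$. Such a $U$ always exists by Nagata~\cite{Na}.
\item Decide whether a given subfield $L$ of $K(x_1,\dots,x_r)$ containing $K$ contains a non-constant polynomial.
\item Decide whether a given divisor is big, $\QQ$-effective, or pseudoeffective.
\end{enumerate}

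The first two are the third and fourth problems in the introduction of Derksen and Kemper~\cite{DK}, restricted to linear actions. The third is raised in \cite[Section~2.3]{DK}. The first two problems were solved for reductive groups by Derksen~\cite{De} and Kemper~\cite{Ke}, and for connected unipotent groups in~\cite{DK}. Generators can also be computed if $K(V)^G$ is the field of fractions of $K[V]^G$; see \cite[Section~3.3]{DK} and Kamke and Kemper~\cite{KK}. As for the fourth problem, Yasuda~\cite{Yas} studies the decidability of positivity properties of line bundles and the approximation of the pseudoeffective cone.

We show that all four problems are unsolvable. More precisely:
\begin{itemize}
\item We construct a tower $Y$ of projective bundles over a product of projective spaces such that the big classes, the $\QQ$-effective classes, and the pseudoeffective classes are three non-recursive subsets of $\Pic Y\cong\ZZ^\rho$ (Theorem~\ref{tMain}). One cannot even distinguish Iitaka dimension $-\infty$ from Iitaka dimension $\dim Y$.
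\item We show that the first two problems are unsolvable for one fixed group, a semidirect product of a vector group and a torus. The module is fixed as well, except for the character on a single coordinate (Theorem~\ref{tInv} and Corollary~\ref{cInv}).
\item We show that the third problem is unsolvable for a fixed $r$. Moreover, finitely generated invariant rings admit no computable degree bound, and the above hypothesis on $K(V)^G$ cannot be tested (Corollary~\ref{cInv}).
\end{itemize}
All our varieties, groups and modules are defined over the prime field, and an algorithm is a Turing machine. So the results do not depend on how one computes in $K$. The question of deciding finite generation, also asked in~\cite{DK}, is not treated here.

The proof has three parts. In Section~1 we attach to any graph a variety whose effective cone is governed by the Tits cone of a reflection group. In Section~2 we choose the graph so that this group carries out a universal computation. In Section~3 each input $n$ gives a rational affine space of divisor classes. If the computation halts, this space meets the big cone. Otherwise it touches the pseudoeffective cone only in irrational points, which encode the whole infinite computation.

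Several ingredients come from earlier work. Infinite reflection groups acting on Cox rings underlie the counterexamples to Hilbert's fourteenth problem of Mukai~\cite{Mu}, who built on those of Nagata; see Tevelev~\cite{Te} for recent progress. Our involutions are of the type used by Cantat and Oguiso~\cite{CO} and Y\'a\~nez~\cite{Ya} to identify movable cones of certain Calabi--Yau complete intersections with Tits cones. Section~1 adapts their method to arbitrary graphs and to universal families. Dube~\cite{Du} encoded word problems in attractors of iterated function systems. The link between monotone relations and the determinant form on $2\times2$ matrices is familiar from anti-de Sitter geometry~\cite{Me}. Passing from several line bundles to one by means of a split projective bundle goes back to Cutkosky~\cite{Cu}.

\section{Varieties attached to graphs}

In this section we construct a supply of varieties whose effective classes are known exactly and whose Cox rings are invariant rings.

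\subsection{The Cox ring and its involutions}

\begin{con}\label{cGraph}
A \emph{graph} is finite and has no loops, but it may have multiple edges. We write $\mathcal I$ for the set of vertices, $\mathcal E$ for the set of edges, and $m_{ij}$ for the number of edges joining $i$ and $j$. We assume that each vertex $i$ lies on $d_i\ge2$ edges.
\end{con}

Put $V_i:=K^{d_i+2}$. Let $Z$ be the variety of all tuples consisting of a vector $x_i\in V_i\setminus\{0\}$ and a quadratic form $Q_i$ on $V_i$ for each vertex $i$, and a bilinear form $B_e$ on $V_i\times V_j$ for each edge $e$ with ends $i,j$, subject to
\[
Q_i(x_i)=0,\qquad B_e(x_i,x_j)=0.
\]
This is a vector bundle over $\prod_i(V_i\setminus\{0\})$, so it is smooth and irreducible. The ring $R:=K[Z]$ is graded by
\[
\Lambda:=\ZZ^{\mathcal I}\times\ZZ^{\mathcal I}\times\ZZ^{\mathcal E},
\]
where $\delta=(\lambda,\mu,\nu)$ records the degrees in the $x_i$, the $Q_i$, and the $B_e$.

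Taking each $x_i$, $Q_i$ and $B_e$ non-zero and up to scalars, we obtain a projective variety $X$. It is a fibre product of projective bundles over $\prod_i\PP^{d_i+1}$, and $\Pic X=\Lambda$. The loci $Q_i=0$ and $B_e=0$ have codimension at least two in $Z$, so $H^0(X,\delta)=R_\delta$. Thus $R$ is the Cox ring of $X$.

For a vertex $i$, let $s_i$ be the involution of $\Lambda$ given by
\begin{equation}\label{eS}
\lambda_i\mapsto-\lambda_i,\quad
\lambda_j\mapsto\lambda_j+2m_{ij}\lambda_i\ \ (j\ne i),\quad
\mu_i\mapsto\mu_i+\lambda_i,\quad
\nu_e\mapsto\nu_e+2\lambda_i\ \ (e\ni i),
\end{equation}
with the other coordinates unchanged. Let $W$ be the group generated by the $s_i$.

\begin{lemma}\label{lInv}
For each $i$ there is a $K$-algebra automorphism of $R$ which maps every $R_\delta$ onto $R_{s_i\delta}$.
\end{lemma}

\begin{proof}
Write $x=x_i$, $Q=Q_i$, $d=d_i$. The edges through $i$ give linear forms $l_1,\dots,l_d$ on $V_i$, namely the $B_e(\cdot,x_j)$, and these vanish at $x$. As $V_i/Kx$ has dimension $d+1$, there is a vector $y$, unique modulo $Kx$, with
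\[
(l_1\wedge\dots\wedge l_d)(z_1,\dots,z_d)=\det(x,y,z_1,\dots,z_d)\quad\text{for all }z_k\in V_i.
\]
Locally on $Z$ we can choose $y$ to be regular. Put
\[
b:=Q(x+y)-Q(y),\qquad x':=Q(y)\,x-b\,y.
\]
Since $Q(x)=0$, adding a multiple of $x$ to $y$ changes neither $b$ nor $x'$. So $x'$ is regular on $Z$. We have $Q(x')=0$. Where the $l_k$ are independent, $x$ and $y$ span their common kernel, so $l_k(x')=0$ on all of $Z$.

If $x'=0$, then either the $l_k$ are dependent, or they are independent and $Q$ vanishes on the plane $Kx+Ky$. In each fibre of the vector bundle $Z$, the $l_k$ vary freely in a space of dimension $d+1$, independently of $Q$. So both conditions have codimension two. Replacing $x$ by $x'$ therefore defines a morphism $\iota\colon Z'\to Z$ on an open set $Z'$ with $K[Z']=R$.

On the dense set where $b\ne0$, we can repeat the construction for $x'$ using $y'=x/b$. Then $Q(y')=0$ and $b'=-b$, so $x''=x$. Hence $\iota^*$ is an involution of $R$. Finally, $x'$ has degree $-1$ in $x$, degree $1$ in $Q$, and degree $2$ in each $l_k$. This gives~\eqref{eS}.
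\end{proof}

\subsection{The effective cone}

Inequalities between vectors are meant coordinatewise.

\begin{prop}\label{pEff}
We have $R_\delta\ne0$ if and only if $w\delta\ge0$ for some $w\in W$. For each $w\in W$, the algebra $R^w:=\bigoplus_{w\delta\ge0}R_\delta$ is finitely generated.
\end{prop}

\begin{proof}
Classes $\delta\ge0$ are globally generated, so one implication follows from Lemma~\ref{lInv}. Conversely, $R_\delta\ne0$ implies $\mu,\nu\ge0$, since regular functions on $Z$ are polynomial on the fibres. If some $\lambda_i$ is negative, then $R_{s_i\delta}\ne0$, and $s_i$ lowers $\sum_j\mu_j$. So we reach a non-negative class after finitely many steps.

The multigraded section ring of finitely many globally generated line bundles on a projective variety is finitely generated (Zariski; see \cite[Lemma~2.8]{HK}). This applies to $\bigoplus_{\delta\ge0}R_\delta$, which is isomorphic to $R^w$.
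\end{proof}

In particular, the pseudoeffective cone in $\Lambda_\RR$ is $W$-stable, and $\mu,\nu\ge0$ on it. The group $W$ also acts on the coordinates $\lambda$ alone. The \emph{Tits cone} is $\mathcal T:=W\cdot\RR_{\ge0}^{\mathcal I}$. Every pseudoeffective class has $\lambda\in\overline{\mathcal T}$. We write $|\lambda|:=\sum_i\lambda_i$.

\begin{lemma}\label{lBound}\
\begin{enumerate}
\item[(a)] If $(\lambda,\mu,\nu)=w(\lambda^0,0,0)$ with $w\in W$ and $\lambda^0\ge0$, then all $\mu_i$ and $\nu_e$ lie between $0$ and $|\lambda|$.
\item[(b)] If $\lambda$ lies in the interior of $\overline{\mathcal T}$ and all $\mu_i$ and $\nu_e$ exceed $|\lambda|$, then $(\lambda,\mu,\nu)$ is big.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eS}, the function $|\lambda|-\sum_i(2d_i-2)\mu_i$ is $W$-invariant, and so is $\nu_e-2\mu_i-2\mu_j$ for an edge $e$ with ends $i,j$. Since $\mu\ge0$ and $d_i\ge2$, part~(a) follows. Adding non-negative classes and taking limits, we see that a class is pseudoeffective whenever $\lambda\in\overline{\mathcal T}$ and all $\mu_i,\nu_e\ge|\lambda|$. This gives~(b).
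\end{proof}

The next lemma is Selling's classical reduction of binary quadratic forms.

\begin{lemma}\label{lTri}
For a triangle with simple edges, identify $\lambda\in\RR^3$ with the symmetric matrix
\[
P=\begin{pmatrix}\lambda_1+\lambda_3&\lambda_3\\ \lambda_3&\lambda_2+\lambda_3\end{pmatrix}.
\]
Then $\mathcal T$ consists of positive semidefinite matrices and contains all rational ones.
\end{lemma}

\begin{proof}
We have $P=\sum\lambda_ia_ia_i^T$, where $a_1,a_2$ is the standard basis and $a_1+a_2+a_3=0$. By the parallelogram law, $s_3P=gPg^T$, where $g$ fixes $a_1$ and negates $a_2$. The same holds with the indices permuted, so $W$ preserves semidefiniteness. On positive semidefinite matrices, $|\lambda|=P_{11}+P_{22}-P_{12}\ge0$. If $\lambda_i<0$, then $s_i$ lowers $|\lambda|$. For integral positive semidefinite $P$ this can happen only finitely often.
\end{proof}

\subsection{A linear action}

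\begin{prop}\label{pLin}
There is a vector group $N$ acting linearly on a vector space $V_0$ with $K[V_0]^N\cong R$. The $\Lambda$-grading of $R$ is induced by a torus that acts linearly on $V_0$ and normalizes $N$.
\end{prop}

\begin{proof}
Let $M$ be the direct sum of the spaces $\bigwedge^2V_i^*\otimes V_i^*$ for all vertices and the spaces
\[
\textstyle(\bigwedge^2V_i^*\otimes V_j^*)\oplus(V_i^*\otimes\bigwedge^2V_j^*)
\]
for all edges. For $x=(x_i)\in V':=\bigoplus V_i$, define a linear map $\pi_x$ from $M$ to the space of all tuples $(Q_i,B_e)$ as follows. Contract each alternating form with the corresponding $x_i$. Then multiply the two linear forms (for a vertex), or add the two bilinear forms (for an edge).

Suppose that all $x_i$ are non-zero. Contraction gives an exact sequence $\bigwedge^3V_i^*\to\bigwedge^2V_i^*\to x_i^\perp\to0$. So $\pi_x$ maps $M$ onto the fibre of $Z$ over $x$. The kernel of $x_i^\perp\otimes V_i^*\to S^2V_i^*$ is spanned by the $l\otimes l'-l'\otimes l$ with $l,l'\in x_i^\perp$. The spaces $x_i^\perp\otimes V_j^*$ and $V_i^*\otimes x_j^\perp$ meet in $x_i^\perp\otimes x_j^\perp$. Hence $\ker\pi_x$ is spanned by
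\begin{itemize}
\item the pure tensors whose alternating factor is $x_i\lrcorner\,\chi$ with $\chi\in\bigwedge^3V_i^*$;
\item for a vertex $i$, the elements $\psi\otimes(x_i\lrcorner\,\psi')-\psi'\otimes(x_i\lrcorner\,\psi)$;
\item for an edge with ends $i,j$, the elements $\bigl(\psi\otimes(x_j\lrcorner\,\psi'),\,-(x_i\lrcorner\,\psi)\otimes\psi'\bigr)$.
\end{itemize}
Here $\psi,\psi'$ are alternating 2-forms. Each of these elements depends linearly on $x$.

Let $N$ be the space of all linear maps $f\colon V'\to M$ with $\pi_x(f(x))=0$ for all $x$. It acts linearly on $V_0:=V'\oplus M$ by $(x,m)\mapsto(x,m+f(x))$. The open subset of $V_0$ where all $x_i\ne0$ has a complement of codimension at least two. On it, $(x,m)\mapsto(x,\pi_x(m))$ is a surjection of vector bundles onto $Z$ whose fibres are the $N$-orbits. It splits locally, so $K[V_0]^N=K[Z]$.

The torus with character group $\Lambda$ acts on each summand of $V_0$ by a unique scalar making this surjection equivariant. This action normalizes $N$ by the definition of $N$.
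\end{proof}

\section{A reflection group that computes}

We now encode a computation in a decreasing relation on the real line, and this relation in a graph. The field $K$ plays no role in this section.

\subsection{Tag systems}

A \emph{2-tag system} is a finite alphabet $\Sigma$ with a word $\Pi(x)$ for every $x\in\Sigma$. One step transforms a word $xy\zeta$, with $x,y\in\Sigma$, into $\zeta\,\Pi(x)$. The \emph{run} of a word is the sequence of words obtained by repeating this step.

\begin{theorem}[Cocke and Minsky]\label{tTag}
There are a 2-tag system, a letter $\lh\in\Sigma$, and words $\zeta_0,\zeta_1$ of length at least two with the following properties. For every $n\ge0$, all words in the run of $\zeta_0\zeta_1^{2n}$ have length at least two. The set $\HH$ of those $n$ for which some word in this run begins with $\lh$ is not recursive.
\end{theorem}

See \cite{CM} or \cite[Section~14.6]{Mi}. The simulation given there represents a two-symbol Turing machine in state $i$, whose two half-tapes are the binary numbers $a$ and $b$, by the word $A_ix_i(\alpha_ix_i)^aB_ix_i(\beta_ix_i)^b$. Take $a=0$, $b=2n$, and a machine whose halting problem on these inputs is undecidable. Let it keep moving after it has entered its halting state, and let $\lh$ be the letter $A_i$ of that state. We fix such a system from now on.

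\subsection{Words and intervals}

Let $\mathcal A$ consist of $\Sigma$, three further letters $\lt,\lm,\lc$, and four \emph{padding letters}. We identify $\mathcal A$ with $\{0,\dots,l\}$ so that $\lt=0$ and the padding letters are $1,2,3,4$. Let $\Gamma$ be the free product of groups of order two generated by $\mathcal A$. Its elements are the \emph{reduced} words, in which no two adjacent letters are equal. For a reduced word $p=sa$ with last letter $a$, we write $\widehat p:=sas^{-1}$.

Consider the matrices $\sigma:=\mat2{-1}5{-2}$ and $\tau:=\mat1201$ in $\mathrm{SL}_2(\ZZ)$. We let $\Gamma$ act on $\PP^1(\RR)$, the letter $a$ acting as the M\"obius involution $\tau^a\sigma\tau^{-a}$. Put $I_a:=[2a,2a+1]$. Outside $(0,1)$ we have $|5z-2|\ge2$ and $\sigma(z)\in[\frac13,\frac12]$. So $a$ maps the complement of $I_a$ into $I_a$. On this complement it shrinks lengths by a factor of at least $4$, and it at least doubles the denominator of every rational number.

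For a reduced word $p=sa$ put $I(p):=s(I_a)$. This is a compact interval with rational endpoints, and $\widehat p$ maps its complement into it. We have $I(p')\subseteq I(p)$ if $p$ is a prefix of $p'$, and the two intervals are disjoint if neither word is a prefix of the other. For an infinite reduced word $\omega$, the intervals of its prefixes shrink to a point $[\omega]$. This point is irrational, since otherwise deleting first letters would lower its denominator forever.

The interval $J:=[2,9]$ contains $I_a$ for every padding letter $a$.

\subsection{The automaton}

Our automaton reads reduced words. Its \emph{states} are the four elements $\varnothing,\lt,\lm,\lt\lm$ of $\Gamma$, where $\varnothing$ is the empty word. A \emph{rule} is a reduced word $sa$, with $s$ a state and $a$ a letter, which is not itself a state. No rule is a prefix of another, so the intervals of the rules are disjoint.

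The automaton starts in the state $\varnothing$. Suppose that it reads the letter $a$ in the state $s$. If the element $sa\in\Gamma$ is a state, it moves to that state. Otherwise it stays in $s$ and \emph{applies} the rule $sa$. Thus the changes of state are the edges of the path
\[
\lm\ \overset{\lm}{\longleftrightarrow}\ \varnothing\ \overset{\lt}{\longleftrightarrow}\ \lt\ \overset{\lm}{\longleftrightarrow}\ \lt\lm .
\]
Since the input is reduced, the automaton cannot turn back on this path without applying a rule. Hence the $k$-th rule $p_k$ is applied within the first $4k$ letters, and $p_{k+1}\ne p_k$. At every moment the word read so far equals $\widehat p_1\cdots\widehat p_k\,s$ in $\Gamma$, where $p_1,\dots,p_k$ are the rules applied so far and $s$ is the current state.

Next we define the output. For $x\in\Sigma$ put $\overline x:=x\lc\lt$, and extend this multiplicatively to words over $\Sigma$. For a rule $p$ put
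\[
o(p):=\begin{cases}4\,\overline{\Pi(x)}\,\lm&\text{if }p=x\in\Sigma,\\ 4\,\lm&\text{if }p=\lc,\\ 4\,1&\text{otherwise.}\end{cases}
\]
Choose distinct reduced words $g(p)$ in the letters $1,2,3$, all of the same length, such that the intervals $I(g(p))$ lie on the real line in the order opposite to that of the $I(p)$. This is possible if the length is large. Put $q(p):=g(p)o(p)$. The purpose of the padding is the following property:
\begin{equation}\label{eMono}
\text{if $I(p)$ lies to the left of $I(p')$, then $I(q(p))$ lies to the right of $I(q(p'))$.}
\end{equation}

On applying the rule $p$, the automaton writes $\widehat{q(p)}$. For a sequence of rules $p_1,p_2,\dots$ we abbreviate $q_k=q(p_k)$, $g_k=g(p_k)$, $o_k=o(p_k)$, and
\[
\mathbf p_k:=\widehat p_1\cdots\widehat p_k,\qquad \mathbf q_k:=\widehat q_1\cdots\widehat q_k.
\]
The total output for an infinite reduced word $\omega$ is the reduced form of
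\[
\Phi(\omega):=\widehat q_1\widehat q_2\cdots=g_1\,\widehat o_1\,(g_1^{-1}g_2)\,\widehat o_2\,(g_2^{-1}g_3)\cdots.
\]
Cancellation occurs only inside the parentheses, and each of them retains at least two padding letters. So $\mathbf q_{k-1}q_k$ is a prefix of $\Phi(\omega)$ of length at least $5k-2$.

Put $A_n:=\overline{\zeta_0}\,\overline{\zeta_1}^{\,2n}$. This is a reduced word of length at least $6$ ending in $\lt$. If two infinite reduced words agree in their first $4k$ letters, then their images under $\omega\mapsto A_n\Phi(\omega)$ agree in the first $4(k+1)$ letters. By iteration there is a unique infinite reduced word $\omega_n$ with
\[
\omega_n=A_n\,\Phi(\omega_n).
\]
When the automaton reads $\omega_n$, it first reads $A_n$ and then its own output.

\begin{lemma}\label{lSim}
While reading $\omega_n$, the automaton applies the rule $\lh$ if and only if $n\in\HH$.
\end{lemma}

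\begin{proof}
Padding letters do not change the state and produce only padding, so we omit them from all words. Call a word $\lm z\lm$ a \emph{comment} if $z$ does not contain $\lm$. The definitions give the following.
\begin{itemize}
\item Reading a comment from the state $\varnothing$ or $\lt$, the automaton returns to that state and writes nothing.
\item Reading $\overline x$ from the state $\lt$, it writes nothing and ends in the state $\varnothing$.
\item Reading $\overline x$ from the state $\varnothing$, it applies the rules $x$ and $\lc$ and ends in the state $\lt$. It writes $\overline{\Pi(x)}$, followed by the comment $\lm\,\overline{\Pi(x)}^{\,-1}\lm$.
\end{itemize}
By induction on $k$, the following holds once $2k$ blocks $\overline x$ outside comments have been read. The state is $\varnothing$. The unread part of $A_n$ and of the output so far consists of comments and blocks $\overline x$. These blocks spell the word reached after $k$ steps in the run of $\zeta_0\zeta_1^{2n}$. The induction continues because this word has length at least two. The rule $\lh$ is applied only in the third case above, with $x=\lh$.
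\end{proof}

We call the rectangle $\Omega:=I(\lh)\times I(q(\lh))$ the \emph{window}.

\begin{prop}\label{pDyn}\
\begin{enumerate}
\item[(a)] If $n\notin\HH$, there are an irrational $v\in J$ and an infinite sequence of rules $p_k\ne\lh$ such that $(\mathbf p_ku_0,\mathbf q_kv_0)\to(A_nv,v)$ for all $(u_0,v_0)\in\Omega$.
\item[(b)] If $n\in\HH$, there are rules $p_1,\dots,p_k\ne\lh$ such that
\[
\mathbf q_kI(q(\lh))\subseteq J\quad\text{and}\quad A_n\mathbf q_kI(q(\lh))\subseteq\mathbf p_kI(\lh).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $p_1,p_2,\dots$ be the rules applied on $\omega_n$. Then $\mathbf p_{k-1}I(p_k)$ is the interval of a prefix of $\omega_n$ whose length is between $k$ and $4k$. Likewise $\mathbf q_{k-1}I(q_k)$ is the interval of a prefix of $\Phi(\omega_n)$ of length at least $5k-2$. It lies in $J$, because $\Phi(\omega_n)$ starts with a padding letter. Its image under $A_n$ is the interval of a prefix of $\omega_n$ of length greater than $4k$. Hence
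\[
A_n\mathbf q_{k-1}I(q_k)\subseteq\mathbf p_{k-1}I(p_k).
\]
For (b), apply this to the first occurrence of the rule $\lh$, which exists by Lemma~\ref{lSim}.

In (a) the rule $\lh$ never occurs, so $u_0\notin I(p_k)$ and $v_0\notin I(q_k)$. Therefore $\mathbf p_ku_0\in\mathbf p_{k-1}I(p_k)$ and $\mathbf q_kv_0\in\mathbf q_{k-1}I(q_k)$. Take $v:=[\Phi(\omega_n)]$.
\end{proof}

\subsection{The graph}\label{sGraph}

Let $\MM$ be the space of real $2\times2$ matrices, with the symmetric bilinear form given by $\langle\xi,\xi\rangle=-\det\xi$. For $C,C'\in\mathrm{SL}_2(\RR)$, the map $\xi\mapsto C\xi C'^T$ is an isometry. We have
\begin{equation}\label{ePair}
\langle\eta(u,v),\eta(u',v')\rangle=-\tfrac12(u-u')(v-v'),\quad\text{where }\eta(u,v):=\begin{pmatrix}uv&u\\v&1\end{pmatrix}.
\end{equation}
The \emph{denominator} of $\mat abcd$ at $u$ is $cu+d$. The matrix $C\eta(u,v)C'^T$ equals $\eta(Cu,C'v)$ times the product of the denominators of $C$ at $u$ and of $C'$ at $v$, provided these are non-zero.

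If $\langle\alpha,\alpha\rangle=-2$, the reflection in $\alpha$ is $s_\alpha(\xi)=\xi+\langle\xi,\alpha\rangle\alpha$. Put
\[
\beta:=\begin{pmatrix}1&1\\3&5\end{pmatrix}=3\eta(0,\tfrac13)+2\eta(\tfrac12,1).
\]
A direct calculation gives
\begin{equation}\label{eBeta}
\langle\beta,\beta\rangle=\langle\beta^T,\beta^T\rangle=-2,\qquad
\langle\beta,\beta^T\rangle=0,\qquad
s_\beta s_{\beta^T}(\xi)=-\sigma\xi\sigma^T.
\end{equation}

For a reduced word $p=sa$, let $C_p\in\mathrm{SL}_2(\ZZ)$ be the matrix of $s\tau^a$ whose denominator is positive on $[0,1]$. It maps $[0,1]$ onto $I(p)$, and $C_p\sigma C_p^{-1}$ represents $\widehat p$. Consider the following pairs $(C,C')$:
\[
(C_p,C_{q(p)})\ \text{ for each rule }p\ne\lh,\qquad(\tau^{l+1},\tau^{-1}),\qquad(\tau^{l+2},\tau^{-3}).
\]
Each pair gives two \emph{roots} $C\beta C'^T$ and $C\beta^TC'^T$. We denote the roots by $\alpha_i$.

\begin{lemma}\label{lRoots}
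The roots span $\MM$. Two roots from the same pair are orthogonal. For roots from different pairs, $\langle\alpha_i,\alpha_j\rangle$ is a positive even integer. If $(u_0,v_0)\in\Omega$, then $\langle\eta(u_0,v_0),\alpha_i\rangle>0$ for all $i$.
\end{lemma}

\begin{proof}
Up to an isometry, the roots of the last two pairs are
\[
\mat1135,\quad\mat1315,\quad\mat{-37}{11}{-17}5,\quad\mat{-49}{13}{-19}5,
\]
which are linearly independent. Orthogonality follows from~\eqref{eBeta}.

The roots of a pair $(C,C')$ are positive combinations of matrices $\eta(u,v)$ with $(u,v)$ in the rectangle $C[0,1]\times C'[0,1]$. Take any two among these rectangles and the window. By~\eqref{eMono} and the choice of the last two pairs, one lies strictly to the right of and strictly below the other. So both positivity statements follow from~\eqref{ePair}.

Modulo $2$, the matrices $\sigma$ and $\tau$ are permutation matrices. So all entries of all roots are odd, and $\det(\alpha_i-\alpha_j)=4+2\langle\alpha_i,\alpha_j\rangle$ is divisible by $4$.
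\end{proof}

\begin{con}
From now on the graph is the disjoint union of a triangle and the graph whose vertices are the roots, with $m_{ij}=\frac12\langle\alpha_i,\alpha_j\rangle$ for $i\ne j$. It satisfies Convention~\ref{cGraph} by Lemma~\ref{lRoots}. The symbols $X$, $R$, $\Lambda$ and $W$ refer to this graph.
\end{con}

Let $F\subseteq\Lambda_\RR$ be the rational subspace of those classes for which there is a $\xi\in\MM$ with $\lambda_i=\langle\xi,\alpha_i\rangle$ for all roots. This $\xi$ is unique. We write the elements of $F$ as
\[
\delta=(\xi,P,\mu,\nu),
\]
where $P$ is the symmetric matrix from Lemma~\ref{lTri}. By~\eqref{eS}, $F$ is $W$-stable. The generator belonging to a root $\alpha_i$ acts on $\xi$ as $s_{\alpha_i}$ and fixes $P$. The generators of the triangle fix $\xi$. Moreover, the matrix
\[
\xi^\flat:=\xi-\sum_{\text{roots}}\mu_i\alpha_i
\]
is a $W$-invariant linear function of $\delta$.

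\begin{lemma}\label{lKey}
Let $\eta=\eta(u_0,v_0)$ with $(u_0,v_0)\in\Omega$.
\begin{enumerate}
\item[(a)] If $\delta\in F$ is pseudoeffective, then $\langle\xi,w\eta\rangle\ge\langle\xi^\flat,\eta\rangle$ for all $w\in W$.
\item[(b)] For rules $p_1,\dots,p_k\ne\lh$ there is a product $w_k\in W$ of root generators which acts on $\MM$ as $\xi\mapsto\pm\mathbf p_k\xi\mathbf q_k^T$. We have $w_k\eta=c_k\,\eta(\mathbf p_ku_0,\mathbf q_kv_0)$ with $c_k\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The class $w^{-1}\delta$ is pseudoeffective, so its $\mu$-coordinates are non-negative. Hence $w^{-1}\xi-\xi^\flat$ is a non-negative combination of roots. Pairing with $\eta$ gives~(a), by Lemma~\ref{lRoots}.

By~\eqref{eBeta}, the product of the two reflections belonging to a rule $p$ is $\xi\mapsto\pm\widehat p\,\xi\,\widehat{q(p)}{}^T$. Multiplying these gives $w_k$. The first paragraph, applied to the non-negative class $(\eta,0,0,0)$, shows that $w_k\eta-\eta$ is a non-negative combination of roots. Every root has a positive lower right entry, so the lower right entry $c_k$ of $w_k\eta$ is at least $1$.
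\end{proof}

\section{Unsolvable problems}

We first translate the condition $n\in\HH$ into a statement about affine spaces of classes on $X$. Then we pass to single divisors, and finally to invariants.

\subsection{Three families of parallel subspaces}

For $x\in\Sigma$, the transformation $\overline x=x\lc\lt$ has its pole in $I_\lt=[0,1]$ and maps $[2,\infty)$ into $I_x\subseteq(9,\infty)$. We represent it by the matrix in $\mathrm{SL}_2(\ZZ)$ whose denominator is positive on $[2,\infty)$. Taking products gives matrices $A$ for $\overline{\zeta_0}$, $\gamma$ for $\overline{\zeta_1}$, and $A_n=A\gamma^{2n}$, all with positive denominators on $J$.

Put $\varepsilon:=\mat01{-1}0$, and define a linear form $\varphi$ on symmetric matrices by
\[
\gamma P-P\gamma^T=\varphi(P)\,\varepsilon .
\]
Then $\varphi(\gamma P\gamma^T)=\varphi(P)$. For $v\in J$, the number $\varphi(\eta(v,v))$ is a positive multiple of $\gamma v-v$, so it is positive.

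Let $v_*$ be the left endpoint of $I(q(\lh))$. Define subspaces $L_1\supset L_2\supset L_3$ of $\MM$ by
\[
L_1:=\MM,\qquad L_2:=\operatorname{span}\{\eta(u,v_*)\mid u\in\RR\},\qquad L_3:=0.
\]
The plane $L_2$ is rational, and it is totally isotropic by~\eqref{ePair}. For $j=1,2,3$ put
\[
F_n^j:=\bigl\{\delta\in F\ \big|\ \varphi(P)=1,\ \ \xi=A\gamma^nP(\gamma^{-n})^T,\ \ \xi^\flat\in L_j\bigr\}.
\]
Write $\gamma^n=a_n+b_n\gamma$ with integers $a_n,b_n$. Then $\gamma^nP-P(\gamma^n)^T=b_n\varphi(P)\varepsilon$. So, given $\varphi(P)=1$, the second condition says
\begin{equation}\label{eShift}
\xi=AP+b_nA\varepsilon(\gamma^{-n})^T.
\end{equation}
Since the roots span $\MM$, the third condition can be met by a choice of $\mu$. Thus $F_n^j$ is a translate of a rational linear subspace $F^j$ which \emph{does not depend on $n$}.

For $\delta\in F_n^1$ put $P':=\gamma^{-n}P(\gamma^{-n})^T$. Then $\varphi(P')=1$ and $\xi=A_nP'$. We say that $\delta$ \emph{lies over} $v\in J$ if
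\[
P'=\eta(v,v)/\varphi(\eta(v,v)).
\]
This condition determines $\xi$ and $P$, and it makes $\xi$ a positive multiple of $\eta(A_nv,v)$. A class lies over at most one $v$, and $v$ is rational if the class is.

\begin{lemma}\label{lTouch}
Let $\delta\in F_n^1$ be pseudoeffective and let $v\in J$. If $\langle\xi,\eta(A_nv,v)\rangle\ge0$, then $\delta$ lies over $v$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lTri}, $P$ is positive semidefinite, and hence so is $P'$. The matrix $\eta(A_nv,v)$ is a positive multiple of $A_n\eta(v,v)$. So the hypothesis says
\[
0\le\langle P',\eta(v,v)\rangle=-\tfrac12\,(1,-v)\,P'\,(1,-v)^T.
\]
Therefore $P'$ annihilates $(1,-v)^T$, so it is a multiple of $\eta(v,v)$. The factor is determined by $\varphi(P')=1$.
\end{proof}

Fix a bounded neighbourhood $\mathcal B$ of the compact set $\{\eta(v,v)/\varphi(\eta(v,v))\mid v\in J\}$. Call $\delta\in F_n^1$ \emph{small} if $P'\in\mathcal B$ and all $\mu_i,\nu_e$ lie between $0$ and $|\lambda|+1$. The norms of the small classes are bounded by an exponential function of $n$.

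\begin{prop}\label{pMain}\
\begin{enumerate}
\item[(a)] Let $n\notin\HH$. Then $F_n^1$ contains no rational pseudoeffective class, and $F_n^3$ contains a small pseudoeffective class.
\item[(b)] Let $n\in\HH$. Then $F_n^1$ contains a small big class, $F_n^2$ contains a small rational $\QQ$-effective class, and $F_n^3$ contains no pseudoeffective class. All pseudoeffective classes in $F_n^2$ have the same $\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Take $v$ and the rules $p_k$ from Proposition~\ref{pDyn}(a). Let $\eta=\eta(u_0,v_0)$ for a rational point of $\Omega$. With $w_k$ and $c_k$ as in Lemma~\ref{lKey}(b),
\[
w_k\eta/c_k\longrightarrow\eta(A_nv,v).
\]
The matrices $w_k\eta$ lie in a fixed rational lattice. If a subsequence of the $c_k$ were bounded, then $w_k\eta$ would take only finitely many values on it, and $v$ would be rational. So $c_k\to\infty$.

Let $\delta\in F_n^1$ be pseudoeffective. Dividing the inequality $\langle\xi,w_k\eta\rangle\ge\langle\xi^\flat,\eta\rangle$ of Lemma~\ref{lKey}(a) by $c_k$ and passing to the limit gives $\langle\xi,\eta(A_nv,v)\rangle\ge0$. By Lemma~\ref{lTouch}, $\delta$ lies over $v$. So it is not rational.

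Now let $\xi=c\,\eta(A_nv,v)$ and $P$ be the matrices determined by lying over $v$. Choose rational positive semidefinite matrices $P_k\to P$. By Lemma~\ref{lTri}, $P_k=w_k'P_k^0$, where $w_k'$ is a product of generators of the triangle and $P_k^0$ has non-negative $\lambda$-coordinates. The classes
\[
\delta_k:=w_kw_k'\bigl((c/c_k)\eta,\,P_k^0,\,0,\,0\bigr)
\]
are pseudoeffective. Their first two components tend to $\xi$ and $P$, so they are bounded by Lemma~\ref{lBound}(a). Their invariants $\xi^\flat=(c/c_k)\eta$ tend to $0$. Any limit point of the $\delta_k$ is therefore a small pseudoeffective class in $F_n^3$.

(b) Take $p_1,\dots,p_k$ from Proposition~\ref{pDyn}(b), and let $w_k$ be as in Lemma~\ref{lKey}(b). For $v_0\in I(q(\lh))$ put
\[
v:=\mathbf q_kv_0\in J,\qquad u_0:=\mathbf p_k^{-1}A_nv\in I(\lh),\qquad\eta:=\eta(u_0,v_0).
\]
Then $w_k\eta$ is a positive multiple of $\eta(A_nv,v)$. By Lemmas~\ref{lKey}(a) and~\ref{lTouch}, a pseudoeffective class in $F_n^1$ with $\langle\xi^\flat,\eta\rangle=0$ lies over $v$. A pseudoeffective class in $F_n^3$ would thus lie over $\mathbf q_kv_0$ for every $v_0$, which is impossible.

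From now on let $v_0=v_*$. Then $\eta\in L_2$. As $L_2$ is totally isotropic, every pseudoeffective class in $F_n^2$ lies over $v$. This determines its $\lambda$.

The numbers $v$ and $u_0$ are rational. So the matrices determined by lying over $v$ are $\xi=c\,w_k\eta$, with $c>0$ rational, and a rational positive semidefinite $P$. Write $P=w'P^0$ as in part~(a). Then
\[
w_kw'(c\eta,P^0,0,0)
\]
is rational and $\QQ$-effective by Proposition~\ref{pEff}. It lies in $F_n^2$ because $\xi^\flat=c\eta$, and it is small by Lemma~\ref{lBound}(a).

Finally, all $\langle\eta,\alpha_i\rangle$ are strictly positive. So the $\lambda$-coordinates of $c\,w_k\eta$ lie in the interior of the Tits cone of the root graph. Replace $P'$ by a nearby positive definite matrix with $\varphi(P')=1$, and change $\xi=A_nP'$ and $P$ accordingly. By Lemma~\ref{lTri}, $\lambda$ now lies in the interior of $\overline{\mathcal T}$. Set all $\mu_i$ and $\nu_e$ equal to $|\lambda|+1$. The resulting class in $F_n^1$ is small, and it is big by Lemma~\ref{lBound}(b).
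\end{proof}

\subsection{Divisors on one variety}

For $j=1,2,3$ choose a basis of $F^j$ lying in $\Lambda$. Let $\Theta_j$ consist of these vectors and their negatives, and let $\Delta_j$ be its convex hull. This is a neighbourhood of $0$ in $F^j$. Let $Y$ be the fibre product over $X$ of the three projective bundles
\[
\operatorname{Proj}\operatorname{Sym}\Bigl(\bigoplus_{\theta\in\Theta_j}\mathcal O_X(\theta)\Bigr).
\]
Then $Y$ is smooth, projective and rational, and $\Pic Y=\Lambda\times\ZZ^3$. Its Cox ring is the polynomial ring $R[y]$ with one variable $y_{j,\theta}$ of degree $(-\theta,e_j)$ for each $j$ and each $\theta\in\Theta_j$. Here $e_1,e_2,e_3$ is the standard basis of $\ZZ^3$. For $D=(\delta,k_1,k_2,k_3)$ with all $k_j\ge0$, put
\[
\Delta(D):=\delta+k_1\Delta_1+k_2\Delta_2+k_3\Delta_3\subseteq\Lambda_\RR .
\]

\begin{lemma}\label{lBundle}
Such a class $D\in\Pic Y$ is $\QQ$-effective if and only if $\Delta(D)$ contains a rational $\QQ$-effective class. It is pseudoeffective if and only if $\Delta(D)$ contains a pseudoeffective class. It is big if all $k_j>0$ and $\Delta(D)$ contains a big class.
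\end{lemma}

\begin{proof}
By the description of the Cox ring, the rational effective cone of $Y$ is the sum of that of $X$ and the cone spanned by the $(-\theta,e_j)$. This is the first assertion. In such a sum, the second summand is bounded in terms of the $k_j$. So the closure of the sum is the sum of the closures. This gives the second assertion, also for real classes $D$. The hypothesis of the third assertion is an open condition on real classes $D$ and implies pseudoeffectivity.
\end{proof}

\begin{theorem}\label{tMain}
There are computable sequences $D_n^1,D_n^2,D_n^3\in\Pic Y$ with the following properties.
\begin{enumerate}
\item[(a)] If $n\in\HH$, then $D_n^1$ is big. Otherwise $R(Y,D_n^1)=K$.
\item[(b)] The ring $R(Y,D_n^2)$ is finitely generated for every $n$. It equals $K$ if and only if $n\notin\HH$.
\item[(c)] The class $D_n^3$ is pseudoeffective if and only if $n\notin\HH$.
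\end{enumerate}
Hence no algorithm decides whether an element of $\Pic Y$ is big, whether it is $\QQ$-effective, or whether it is pseudoeffective.
\end{theorem}

The sequences are produced by the following algorithm. It uses three pieces of fixed data: a rational symmetric matrix $P_0$ with $\varphi(P_0)=1$, four roots forming a basis of $\MM$, and a sufficiently large integer $c_0$.

\begin{alg}[Divisors attached to an input]\label{aDiv}\mbox{}
\begin{description}
\item[Input:] An integer $n\ge0$.
\item[Output:] Classes $D_n^1,D_n^2,D_n^3$ as in Theorem~\ref{tMain}.
\end{description}
\begin{enumerate}
\item Compute $\xi:=A\gamma^nP_0(\gamma^{-n})^T$.
\item Write $\xi=\sum\mu_i\alpha_i$ in terms of the four chosen roots. Set all other $\mu_i$ equal to zero, and put $\delta_n:=(\xi,P_0,\mu,0)$.
\item With $k:=c_0^{n+1}$, form
\[
D_n^1:=(\delta_n,k,k,k),\qquad D_n^2:=(\delta_n,0,k,k),\qquad D_n^3:=(\delta_n,0,0,k).
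\]
\item Multiply these classes by a positive integer that makes them integral.
\end{enumerate}
\end{alg}

\begin{proof}[Proof of correctness of Algorithm~\ref{aDiv}]
Step~4 only rescales the polytopes $\Delta(D_n^j)$, so we suppress it in the notation. We have $\delta_n\in F_n^3$, and $F^3\subseteq F^2\subseteq F^1$. Hence
\[
\delta_n+k\Delta_j\subseteq\Delta(D_n^j)\subseteq F_n^j .
\]
The norms of $\delta_n$ and of the small classes grow at most exponentially with $n$. So if $c_0$ is large enough, then for all $n$ and $j$ the polytope $\Delta(D_n^j)$ contains every small class of $F_n^j$. Now Proposition~\ref{pMain} and Lemma~\ref{lBundle} give all the assertions, except for finite generation in~(b) when $n\in\HH$.

Let $n\in\HH$ and $D=D_n^2$. With a new variable $z$ of degree $-D$, the ring $R(Y,D)$ is the degree zero part of $R[y,z]$. Consider a non-zero term of degree zero which is divisible by exactly $z^r$, and whose coefficient lies in $R_\delta$. Then $\delta\in r\Delta(D)$. By Proposition~\ref{pMain}(b), the $\lambda$-component of $\delta$ is $r\lambda^*$ for one fixed $\lambda^*\in\mathcal T$. Choose $w\in W$ with $w\lambda^*\ge0$. Since $R_{w\delta}\ne0$, the other coordinates of $w\delta$ are non-negative as well. Thus $R(Y,D)$ is the degree zero part of $R^w[y,z]$. This algebra is finitely generated by Proposition~\ref{pEff}. So is its degree zero part, being the invariant ring of a torus.
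\end{proof}

\subsection{Invariant rings}

Let $N$ and $V_0$ be as in Proposition~\ref{pLin}, and let $T$ be the torus with character group $\Pic Y$. It acts on $V_0$ through the torus with character group $\Lambda$. Put
\[
G:=N\rtimes T .
\]
For $D\in\Pic Y$, let $V_D$ be the direct sum of $V_0$ and a space with coordinates $y_{j,\theta}$ and $z$. We let $N$ fix these coordinates, and we let $T$ act on them according to the degrees $(-\theta,e_j)$ and $-D$. Only the character on the coordinate $z$ depends on $D$. The module $V_D$ can be written down from $D$ in the input format of \cite[Section~1.1]{DK}.

\begin{theorem}\label{tInv}
We have $K[V_D]^G\cong R(Y,D)$ for every $D\in\Pic Y$. In particular, for $D=D_n^2$ the invariant ring is finitely generated for all $n$, and it differs from $K$ exactly for the $n$ in the non-recursive set $\HH$.
\end{theorem}

\begin{proof}
By Proposition~\ref{pLin}, $K[V_D]^N=R[y,z]$. Its $T$-invariants form its degree zero part, which is $R(Y,D)$. Now apply Theorem~\ref{tMain}(b).
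\end{proof}

\begin{cor}\label{cInv}
Let $G$ be as above and let $r$ be the common dimension of the $V_D$. In (a)--(d) the input is an $r$-dimensional $G$-module $V$ defined over the prime field. No algorithm does any one of the following:
\begin{enumerate}
\item[(a)] return a finite generating set of $K[V]^G$ whenever one exists;
\item[(b)] return a bound for the degrees in some generating set of $K[V]^G$ whenever one exists;
\item[(c)] return the transcendence degree of $K[V]^G$, or equations and inequations for a quasi-affine variety $U$ with $K[U]\cong K[V]^G$;
\item[(d)] decide whether $K(V)^G$ is the field of fractions of $K[V]^G$;
\item[(e)] decide whether $L\cap K[x_1,\dots,x_r]=K$, where the field $L$ is generated over $K$ by given rational functions with coefficients in the prime field.
\end{enumerate}
\end{cor}

\begin{proof}
Apply an algorithm as in (a), (b) or (c) to $V_D$ with $D=D_n^2$. Its output would tell us whether $K[V_D]^G=K$, contrary to Theorem~\ref{tInv}. In (b) we would compute all invariants up to the given degree by linear algebra. In (c) we would compute $\dim U$, which equals the transcendence degree of $K[U]$.

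For (d) and (e), choose non-zero homogeneous elements $f_1,\dots,f_\rho$ of $R[y]$, defined over the prime field, whose degrees form a basis of $\Pic Y$. For instance, take one coordinate of each $x_i$, $Q_i$ and $B_e$, and one variable $y_{j,\theta}$ for each $j$. By the proof of Proposition~\ref{pLin}, $K(V_D)^N$ is the field of fractions of $R[y,z]$. This is the purely transcendental extension $K(Y)(f_1,\dots,f_\rho,z)$ of $K(Y)$. Let $f^D$ be the Laurent monomial of degree $D$ in the $f_i$. Then
\[
K(V_D)^G=K(Y)(f^Dz).
\]
If $D$ is big, then all its large multiples have sections and define birational maps. So this field is the field of fractions of $R(Y,D)$. If $R(Y,D)=K$, it is not. Thus (d) follows from Theorem~\ref{tMain}(a).

Finally, the field $L=K(V_D)^G$ is generated by $f^Dz$ and a fixed finite set of generators of $K(Y)$. We have $L\cap K[V_D]=K[V_D]^G$. Thus (e) follows from Theorem~\ref{tInv}.
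\end{proof}

The variety $Y$ has very large dimension, and our method gives no information about nef cones. Two questions remain.

\begin{problem}
Is there an algorithm that decides whether a divisor on a smooth projective variety over $\QQ$ is nef?
\end{problem}

\begin{problem}
Find the least dimension in which bigness is undecidable. In particular, is it decidable on surfaces?
\end{problem}

\end{document}
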